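# The Willmore conjecture for the one-phase Bernoulli problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Alt–Caffarelli double cone has the least density among all non-flat homogeneous solutions of the one-phase Bernoulli problem in $\mathbb R^3$, and that it is the only minimizer. This settles the three-dimensional case of a conjecture of Firester, Tsiamis and Zhao. No symmetry, topological or regularity assumption is made on the free boundary. The result follows from a sharp Möbius-invariant inequality of Willmore type, valid on every smooth bounded multiply connected planar domain.

## 1. Introduction

The one-phase Bernoulli problem asks for $U\ge0$ with $\Delta U=0$ in $\{U>0\}$ and $|\nabla U|=1$ on the free boundary $\partial\{U>0\}$. We use the weak formulation of [KW]. A *variational solution* is a pair $(U,\chi)$ such that $U\geq 0$ is Lipschitz and harmonic in $\{U>0\}$, $\chi$ is a $\{0,1\}$-valued Borel function with $\chi\ge \mathbf 1_{\{U>0\}}$, and
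$$\operatorname{div}\big[(|\nabla U|^2+\chi)\,\mathrm{Id}-2\nabla U\otimes\nabla U\big]=0\tag{1.1}$$
in distributions. This class contains the classical solutions and their uniformly Lipschitz limits.

A *cone* is a one-homogeneous $U\not\equiv0$ on $\mathbb R^n$ for which $(U,\mathbf 1_{\{U>0\}})$ is a variational solution. Its *density* is
$$\Theta(U)=|\{U>0\}\cap B_1|/|B_1|.$$
The *flat* cones $(x\cdot e)_+$, $|e|=1$, have density $1/2$. The other cones model singularities of free boundaries.

Let $t_*=0.8335\ldots$ be the positive root of $t\operatorname{artanh}t=1$. The Alt–Caffarelli cone [AC] is the homogeneous extension to $\mathbb R^3$ of
$$\phi_*(x)=t_*\sqrt{1-t_*^2}\;\big(1-x_3\operatorname{artanh}x_3\big)_+,\qquad x\in\mathbb S^2 .$$
Its density is $t_*$. Firester, Tsiamis and Zhao [FTZ] asked which non-flat cone has the least density. They conjectured that in $\mathbb R^3$ and $\mathbb R^4$ it is the axisymmetric one, and singled out the three-dimensional case as the one-phase analogue of the Willmore conjecture.

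### Previous results

The Faber–Krahn inequality gives $\Theta\ge 1/2$. De Silva's flatness theorem [DS] improves this to $\Theta\geq 1/2+\epsilon_n$ for non-flat cones, with a non-explicit $\epsilon_n>0$; see [FTZ, §1.1]. To my knowledge this was the best general bound, even for $n=3$.

In $\mathbb R^3$, two topological types of the link $\{U>0\}\cap\mathbb S^2$ are classified. If the link is a smooth disc, the cone is flat [CJK, S1]. If it is a smooth annulus, the cone is the Alt–Caffarelli cone, by a recent theorem of Parise and Zhu [PZ]; see also [S2]. Links with arbitrarily many boundary components exist [HKM].

For minimal surfaces in $\mathbb S^3$, the corresponding theorem is due to Marques and Neves [MN]. Its extension to higher dimensions is the subject of the preprint [O]. Zhu [Z] obtained partial results for capillary surfaces.

### New results

**Theorem 1.** *Every non-flat cone $U$ in $\mathbb R^3$ satisfies $\Theta(U)\ge t_*$. Equality holds if and only if $U$ is a rotation of the Alt–Caffarelli cone.*

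We deduce this from an inequality in which no equation is assumed.

**Theorem 2.** *Let $G\subset\mathbb R^2$ be a bounded connected smooth domain that is not simply connected. Let $u\in C^\infty(\overline G)$ satisfy $u=0$ and $\partial_\nu u=-1$ on $\partial G$, where $\nu$ is the outer normal. Then*
$$\int_G(\Delta u)^2\ \ge\ 8\pi t_* .$$
*Equality holds if and only if $G$ is a Möbius image of the annulus $\{e^{-1/t_*}<|z|<e^{1/t_*}\}$ and $u$ is biharmonic.*

Without the topological hypothesis, the sharp bound is $\int_G(\Delta u)^2\ge|\partial G|^2/|G|\ge4\pi$, attained on discs. Thus the disc and this annulus play the roles of the round sphere and the Clifford torus.

Call a free boundary point *regular* if near it the free boundary is a smooth hypersurface, with $U$ positive on exactly one side and a classical solution there. Otherwise call it *singular*. Write $\theta(x_0)$ for the Lebesgue density of $\{U>0\}$ at $x_0$.

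**Corollary 3.** *Let $(U,\chi)$ be a variational solution in a domain of $\mathbb R^n$, with $U\not\equiv0$.*

*(a) The set of singular points with $\theta<t_*$ is empty if $n=3$, and has Hausdorff dimension at most $n-4$ if $n\ge4$.*

*(b) If the domain is $\mathbb R^3$ and $\liminf_{R\to\infty}|\{U>0\}\cap B_R|/|B_R|<t_*$, then $U$ is a translate of a flat cone.*

The Alt–Caffarelli cone and its cylinders show that the threshold $t_*$ is optimal in both parts. The least-density problem in dimensions $n\ge4$ is not settled here.

### Method

The strategy is that of Marques and Neves [MN]: a conformal family of nonzero degree, a min–max argument, and a classification of solutions of low index in the spirit of Urbano [U].

The main new step is Proposition 5.1, which replaces Ros's area bound for parallel surfaces [R]. From each Möbius image of $(G,u)$ it produces a spherical domain of area $4\pi t_*$ whose first Dirichlet eigenvalue is at most $2$. The min–max argument uses a semilinear approximation, as in [JP].

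**Notation.** Put
$$A_*=4\pi t_*=10.47\ldots,\qquad m_*=4\pi-A_*=2.09\ldots,$$
and, for $v\in H^1(\mathbb S^2)$,
$$N(v)=\int_{\mathbb S^2}\big(|\nabla v|^2-2v^2\big),\qquad F(v)=N(v)+|\{v>0\}|.$$
Unless stated otherwise, functions vanishing on the boundary of a domain are extended by zero.

## 2. Regularity below density one

We use the following facts about variational solutions; see [We] and [KW, Theorem 1.2 and §3]. Here $x_0$ is a free boundary point.

**(V1)** On a connected domain, either $U\equiv0$ and $\chi$ is constant, or $\chi=\mathbf 1_{\{U>0\}}$ a.e.

**(V2)** The Weiss energy
$$M(x_0,r)=\frac1{|B_1|}\Big(r^{-n}\int_{B_r(x_0)}(|\nabla U|^2+\chi)-r^{-n-1}\int_{\partial B_r(x_0)}U^2\Big)$$
is nondecreasing in $r$, and is constant only if $U$ is homogeneous about $x_0$. Moreover $M(x_0,0+)=\theta(x_0)$, and $\theta$ is upper semicontinuous on the free boundary.

**(V3)** As $r\to0$, the pairs $(r^{-1}U(x_0+r\,\cdot),\chi(x_0+r\,\cdot))$ subconverge in $(C_{\rm loc}\cap H^1_{\rm loc})\times L^1_{\rm loc}$ to a variational solution $(U_0,\chi_0)$. The function $U_0$ is one-homogeneous, and the mean of $\chi_0$ on $B_1$ is $\lim M(x_0,r)$. For entire solutions the same holds as $r\to\infty$.

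The next two lemmas are essentially known. We include the short proofs.

**Lemma 2.1.** *If a cone with $\Theta<1$ is positive on an open half-space, or vanishes on one, then it is flat.*

*Proof.* Let $\phi=U|_{\mathbb S^{n-1}}$ and let $e$ be a unit normal of the half-space. The measure $\mu=(\Delta+n-1)\phi$ is nonnegative, and integration by parts gives
$$\int(x\cdot e)_+\,d\mu=\int_{\mathbb S^{n-1}\cap e^\perp}\phi=\int(x\cdot e)_-\,d\mu .$$
By hypothesis one of the outer integrals vanishes, so all three do. Hence $\phi=\alpha(x\cdot e)_++\alpha'(x\cdot e)_-$. Since $\Theta<1$, one coefficient is zero. By (1.1), the other is $1$. ∎

**Lemma 2.2.** *If $\theta(x_0)<1$, every blow-up at $x_0$ is a cone of density $\theta(x_0)$. If one of them is flat, then $x_0$ is regular.*

*Proof.* Mollifying $U$ in (1.1) gives $|\nabla\chi|\le2\operatorname{Lip}(U)\,\Delta U$ as measures. Let $\delta(r)$ be the mean of $\chi$ on a ball $B_r(y)$, and suppose it is small. Then $U$ has a zero in this ball, so $U\le Cr\chi$ there. Therefore
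$$|\nabla\chi|(B_{r/2}(y))\le Cr^{-2}\int_{B_r(y)}U\le Cr^{n-1}\delta(r).$$
The relative isoperimetric inequality gives $\delta(r/2)\le C\delta(r)^{n/(n-1)}$. So if $\delta(r)$ is below a fixed threshold, then $\delta(2^{-j}r)\to0$ and $U(y)=0$.

It follows that, along a blow-up sequence, the rescaled functions eventually vanish on each compact subset of any open set where $\chi_0=0$. In particular $\chi_0\not\equiv0$. Since also $\chi_0\not\equiv1$, (V1) shows that $U_0$ is a cone.

We have $\theta<1$ at all free boundary points near $x_0$. Suppose that $\varphi$ is smooth and $\varphi_+$ touches $U$ from below or above at such a point, with $\nabla\varphi\neq0$ there. By Lemma 2.1 the blow-ups at that point are flat. Hence $|\nabla\varphi|\le1$ or $|\nabla\varphi|\ge1$ at the point, respectively. Thus $U$ is a viscosity solution near $x_0$.

If $U_0=(x\cdot e)_+$, then for each $\epsilon>0$ some rescaling lies between $(x\cdot e-\epsilon)_+$ and $(x\cdot e+\epsilon)_+$ in $B_1$. For small $\epsilon$, such a viscosity solution has a $C^{1,\alpha}$ free boundary in $B_{1/2}$ [DS, Theorem 1.1]. Smoothness follows from [KN]. ∎

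A *spherical solution* is a pair $(\Omega,\phi)$, where $\Omega\subsetneq\mathbb S^2$ is a connected smooth domain and $\phi\in C^\infty(\overline\Omega)$ satisfies
$$\phi>0,\quad\Delta\phi+2\phi=0\ \text{ in }\Omega,\qquad \phi=0,\quad\partial_\nu\phi=-1\ \text{ on }\partial\Omega .$$

**Lemma 2.3.** *A cone in $\mathbb R^3$ with $\Theta<1$ restricts to a spherical solution.*

*Proof.* At a free boundary point $x_0\ne0$ we have $\theta(x_0)\le M(x_0,\infty)=\Theta<1$. A blow-up there is invariant in the direction $x_0$, so it is a cone in two variables. Such a cone is positive on a half-plane, hence flat. So $x_0$ is regular.

By Faber–Krahn, each component of the link has area at least $2\pi$. Since $\Theta<1$, the link is connected. ∎

## 3. Spherical solutions of index at most four

Let $(\Omega,\phi)$ be a non-flat spherical solution with homogeneous extension $U$. We use its gradient map, whose relation to free boundary minimal surfaces is well known [S1]:
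$$X=\nabla U|_{\Omega}=\nabla\phi+\phi x,\qquad T=dX=\nabla^2\phi+\phi\,\mathrm{Id}.$$
The components of $X$ are harmonic on $\Omega$, and $T$ is symmetric and trace-free.

On $\partial\Omega$ we have $X=-\nu$. Differentiating $|X|=1$ along the boundary shows that $\nu$ is an eigenvector of $T$. Hence
$$\partial_\nu X=\kappa X\quad\text{on }\partial\Omega,\qquad \kappa:=-\nabla^2\phi(\nu,\nu).\tag{3.1}$$
We record three consequences.

* **$\kappa>0$.** Apply Hopf's lemma to the nonconstant subharmonic function $|X|^2$.
* **$\Omega$ is not a disc.** The function $\kappa$ is the geodesic curvature of the boundary of $\mathbb S^2\setminus\Omega$. If this complement were connected, it would be convex and lie in a hemisphere, contrary to Lemma 2.1.
* **The components of $X$ are linearly independent.** If $b\cdot X\equiv0$ with $b\ne0$, then $T$ annihilates the tangential part of $b$. A singular trace-free symmetric $2\times2$ matrix is zero. So $T\equiv0$, and $\phi$ is flat.

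Define
$$Q(f)=\int_\Omega\big(|\nabla f|^2-2f^2\big)-\int_{\partial\Omega}\kappa f^2 .$$
The *index* of $\phi$ is the index of $Q$ on $C^\infty(\overline\Omega)$.

Let $\eta$ be a smooth function on $\mathbb S^2$ and $V$ a smooth vector field with flow $\Phi^V_t$. Put $v_t=(e^{t\eta}\phi)\circ\Phi_t^V$ and $f=\eta\phi+V\cdot\nabla\phi$. Then
$$\frac{d^2}{dt^2}\Big|_{t=0}F(v_t)=2Q(f).\tag{3.2}$$
Indeed, with $\Omega_t=\{v_t>0\}$,
$$\frac d{dt}F(v_t)=-2\int_{\Omega_t}(\Delta v_t+2v_t)\dot v_t+\int_{\partial\Omega_t}(1-|\nabla v_t|^2)\frac{\dot v_t}{|\nabla v_t|}.$$
At $t=0$, the derivative of $|\nabla v_t|^2$ along the moving boundary is $2(\kappa f-\partial_\nu f)$. This gives (3.2).

We need the following theorem of Fraser and Schoen [FS, Theorem 1.2]: *a free boundary minimal annulus immersed in the unit ball, whose coordinate functions are first Steklov eigenfunctions, is congruent to the critical catenoid.* The nodal argument below is also modelled on [FS].

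**Proposition 3.1.** *A non-flat spherical solution of index at most $4$ is a rotation of $\phi_*$.*

*Proof.* Let $\mu_1<\mu_2\le\cdots$ be the eigenvalues of $-\Delta$ on $\Omega$ with boundary condition $\partial_\nu f=\kappa f$. The index is the number of $\mu_j<2$. Testing with a constant gives $\mu_1<0$. By (3.1), $0$ is an eigenvalue of multiplicity at least $3$. Hence $\mu_2=0$.

We claim that $T$ vanishes nowhere. On $\partial\Omega$ this follows from $\kappa>0$. Suppose $T(x_0)=0$ at an interior point, and choose $b\ne0$ orthogonal to $X(x_0)$. The nonzero harmonic function $f=b\cdot X$ vanishes to order at least two at $x_0$, so at least four sectors of alternating sign meet there. By the Jordan curve theorem, $\{f>0\}$ and $\{f<0\}$ cannot both be connected. This contradicts Courant's nodal domain theorem, since $f$ is a second eigenfunction.

The positive eigenspaces of $T$ therefore form a line field on $\overline\Omega$ tangent to the boundary. So $\Omega$ is an annulus. Also $X$ is a conformal harmonic immersion, and by (3.1) it is a free boundary minimal immersion into the unit ball. Its boundary length element is $\kappa\,ds$.

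The form $Q_0(f)=\int_\Omega|\nabla f|^2-\int_{\partial\Omega}\kappa f^2$ has index one, and $Q_0(1)<0$. Hence $Q_0\ge0$ on the $Q_0$-orthogonal complement of $1$, which is $\{f:\int_{\partial\Omega}\kappa f=0\}$. This says that the components of $X$ are first Steklov eigenfunctions. By [FS], the image of $X$ is the critical catenoid.

Finally, $x$ is the unit normal at $X(x)$, so $\phi(x)=X(x)\cdot x$ is the support function of this catenoid. After a rotation it is a multiple of $1-x_3\operatorname{artanh}x_3$. The boundary conditions give $\phi=\phi_*$. ∎

## 4. A Möbius-invariant energy

An *admissible pair* $(\Omega,\psi)$ consists of a connected smooth domain $\Omega\subsetneq\mathbb S^2$ and a function $\psi\in C^\infty(\overline\Omega)$ with $\psi=0$ and $\partial_\nu\psi=-1$ on $\partial\Omega$. Let $k$ be the number of boundary components, and define
$$\mathcal W(\psi)=\int_\Omega\Big(\tfrac12(\Delta\psi)^2-|\nabla\psi|^2+1\Big).$$
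Integration by parts gives
$$\mathcal W(\psi)=|\Omega|+N(\psi)+\tfrac12\int_\Omega(\Delta\psi+2\psi)^2.\tag{4.1}$$
In particular, $\mathcal W=|\Omega|$ for spherical solutions.

Let $\mathring\nabla^2$ denote the trace-free Hessian, and put $Z=\Delta\psi\,\nabla\psi-\frac12\nabla|\nabla\psi|^2$. On a surface of curvature $K$, Bochner's formula reads
$$\operatorname{div}Z=\tfrac12(\Delta\psi)^2-|\mathring\nabla^2\psi|^2-K|\nabla\psi|^2.\tag{4.2}$$
By the boundary conditions, $Z\cdot\nu$ is the geodesic curvature of $\partial\Omega$. Gauss–Bonnet then gives
$$\mathcal W(\psi)=\int_\Omega|\mathring\nabla^2\psi|^2+2\pi(2-k).\tag{4.3}$$

Let $\Pi(z)=(2z,1-|z|^2)/(1+|z|^2)$ be inverse stereographic projection. The round metric is $\rho^{-2}|dz|^2$ with $\rho=(1+|z|^2)/2$. Put
$$G=\Pi^{-1}(\Omega),\qquad u=\rho\cdot(\psi\circ\Pi).$$
Then $u=0$ and $\partial_\nu u=-1$ on $\partial G$ in the Euclidean metric. In complex notation $\rho_{zz}=0$, so
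$$\nabla^2\psi(\partial_z,\partial_z)=\psi_{zz}+2\rho^{-1}\rho_z\psi_z=\rho^{-1}u_{zz}.$$
Hence $\int_\Omega|\mathring\nabla^2\psi|^2=\int_G|\mathring\nabla^2u|^2$, where the right side is Euclidean. If $G$ is bounded, (4.3) and (4.2) with $K=0$ give
$$\mathcal W(\psi)=\tfrac12\int_G(\Delta u)^2.\tag{4.4}$$

The next lemma is an analogue of the Li–Yau inequality [LY].

**Lemma 4.1.** *If $\mathcal W(\psi)<4\pi$, then $\psi>0$ in $\Omega$.*

*Proof.* Otherwise $\psi$ has an interior zero, which we rotate to $\Pi(\infty)$. For large $z$ we then have $u(z)=|z|^2\tilde u(z/|z|^2)$, with $\tilde u$ smooth and $\tilde u(0)=0$. So $\nabla u=O(1)$ and $\nabla^2u=O(|z|^{-2})$.

Integrate the Euclidean version of (4.2) over the exterior domain $G$. There is no contribution from infinity, and each boundary curve has total curvature $-2\pi$. Thus
$$\int_G|\mathring\nabla^2u|^2=\tfrac12\int_G(\Delta u)^2+2\pi k.$$
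By (4.3), $\mathcal W(\psi)\ge4\pi$. ∎

Now rotate so that $G$ is bounded. For $a=(y,r)\in\mathbb H:=\mathbb R^2\times(0,\infty)$ define
$$\Omega_a=\Pi\Big(\frac{G-y}{r}\Big),\qquad\psi_a(\Pi(\zeta))=\frac{2\,u(y+r\zeta)}{r(1+|\zeta|^2)}.\tag{4.5}$$
These pairs are admissible, and $\mathcal W(\psi_a)=\mathcal W(\psi)$ by (4.4). We call them, and their images under isometries, the *Möbius images* of $(\Omega,\psi)$.

Intrinsically, they are the pairs $(\Omega,\psi/\sigma)$ in the round metrics $\sigma^{-2}g_{\mathbb S^2}$, where $\sigma=\sqrt{1+|b|^2}+b\cdot x$ and $b\in\mathbb R^3$. Distinct values of $a$ correspond to distinct values of $b$.

**Lemma 4.2.** *There is at most one $a\in\mathbb H$ for which $\psi_a$ is a non-flat spherical solution.*

*Proof.* Let $\phi$ be such a solution. The Laplacian of $\sigma^{-2}g_{\mathbb S^2}$ is $\sigma^2\Delta$, and
$$(\sigma^2\Delta+2)(\phi/\sigma)=\sigma\Delta\phi-2b\cdot\nabla\phi+2\sqrt{1+|b|^2}\,\phi=-2\,b\cdot X .$$
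By §3, this vanishes identically only if $b=0$. ∎

## 5. Test functions with support of area $A_*$

In §§5–6 we assume:

**(H)** $(\Omega,\psi)$ is admissible, $k\ge2$, $\psi$ is real-analytic in $\Omega$, and $\mathcal W(\psi)\le A_*$.

This hypothesis is Möbius invariant. It implies $\psi>0$, by Lemma 4.1. By analyticity, the level sets and the critical set of $\psi$ in $\Omega$ have measure zero. Also $\mathring\nabla^2\psi\not\equiv0$: otherwise $u$ would be a combination of $1,z_1,z_2,|z|^2$, and $\partial G$ would be a single circle.

Put $A=|\Omega|$ and $\ell=|\partial\Omega|$. We define a Lipschitz function $v=v[\psi]\ge0$ on $\mathbb S^2$ with $|\{v>0\}|=A_*$.

* If $A\ge A_*$, let $v=(\psi-c)_+$, where $c\geq0$ is determined by $|\{\psi>c\}|=A_*$.
* If $A\le A_*$, let $d=\operatorname{dist}(\cdot,\Omega)$ and $\alpha(t)=|\{d\le t\}|$, and put $v=\psi+\ell^{-1}(A_*-\alpha(d))_+$.

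When $A=A_*$, both definitions give $v=\psi$.

We use the classical Fiala–Hartman inequality for parallel sets; see [H] and [SST, Chapter 4]. The function $\alpha$ is Lipschitz, $\alpha'(0+)=\ell$, and
$$\alpha''\le2\pi-\alpha\quad\text{in distributions on }(0,\max d).\tag{5.1}$$
The general inequality has $2\pi$ times the Euler characteristic of $\{d\le t\}$ in place of $2\pi$. Here that set is a connected proper subset of $\mathbb S^2$, so its Euler characteristic is at most one.

**Proposition 5.1.** *Under (H), $N(v[\psi])\le0$. Equality implies that $A=A_*$ and that $\psi$ is a spherical solution.*

*Proof.* If $A=A_*$, this follows from (4.1). We prove strict inequality in the other cases. Write $D=\Delta\psi$ and $p=|\nabla\psi|^2$.

**Case 1: $A<A_*$.** Put $\delta=A_*-A$. In $\Omega$ we have $v=\psi+\delta/\ell$, so $\int_\Omega vD=-\int_\Omega p-\delta$. Expanding $\frac12\int_\Omega(D+2v)^2\ge0$ gives
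$$\int_\Omega(|\nabla v|^2-2v^2)\le\mathcal W(\psi)-A-2\delta\le-\delta .$$
Outside $\Omega$, use the area variable $s=\alpha(d)-A$. Integrating (5.1) against $2\alpha'\geq0$ gives $(\alpha')^2\le\ell^2+(4\pi-2A)s-s^2$. Therefore
$$\begin{aligned}\int_{\mathbb S^2\setminus\Omega}(|\nabla v|^2-2v^2)&\le\ell^{-2}\int_0^\delta\big[\ell^2+(4\pi-2A)s-s^2-2(\delta-s)^2\big]\,ds\\&=\delta-\ell^{-2}\delta^2(A_*-2\pi).\end{aligned}$$
Adding the two estimates gives $N(v)<0$.

**An identity for $A>A_*$.** Now $c>0$. Since $\int vD=-\int|\nabla v|^2$, expanding $\frac12\int_{\{\psi>c\}}(D+2v)^2\ge0$ gives
$$N(v)\le\int_{\{\psi>c\}}\big(\tfrac12D^2-p\big).\tag{5.2}$$
Let $b=\min(c,1)$, and define on $\overline\Omega$
$$w=(b-\psi)_+,\qquad\xi=\frac1{1+b^2-w^2},\qquad Y=\xi p-1,\qquad S=D-2w-3wY .$$
On $\partial\Omega$ we have $\xi=1$ and $Y=0$. So the Lipschitz vector field
$$J=(1-\xi)Z+w\xi Y\,\nabla\psi$$
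vanishes there.

On $\{\psi<b\}$ we have $\nabla\xi=-2w\xi^2\nabla\psi$. The terms of $\operatorname{div}J$ containing $\nabla p\cdot\nabla\psi$ cancel, and (4.2) gives
$$\begin{aligned}&\tfrac12D^2-p+1-\operatorname{div}J-(1-\xi)|\mathring\nabla^2\psi|^2\\&\quad=1+\tfrac12\xi D^2+w\xi D-3w\xi^2Dp-2(\xi+w^2\xi^2)p+(\xi^2+4w^2\xi^3)p^2\\&\quad=\xi\Big[\tfrac12S^2+\big(1+b^2-\tfrac32w^2\big)Y^2\Big].\end{aligned}$$
Call the last expression $\mathcal R$. It is nonnegative because $w\le b\le1$. Put $I=\int_{\{0<\psi<b\}}\mathcal R$.

On $\{\psi>b\}$, the function $\xi$ equals $1/(1+b^2)$ and $J=(1-\xi)Z$. Integrate over $\Omega$ and discard the strictly positive term $\int_\Omega(1-\xi)|\mathring\nabla^2\psi|^2$. We obtain
$$\mathcal W(\psi)>|\{\psi>b\}|+\frac1{1+b^2}\int_{\{\psi>b\}}\big(\tfrac12D^2-p\big)+I.\tag{5.3}$$

**Case 2: $0<c\le1$.** Here $b=c$. Inequalities (5.2) and (5.3) give $N(v)<(1+c^2)(\mathcal W(\psi)-A_*)\le0$.

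**Case 3: $c>1$.** Here $b=1$, and we must also control the region $\{1<\psi<c\}$. For $1\le t\le c$ put
$$m(t)=4\pi-|\{\psi>t\}|,\qquad q(t)=-\int_{\{\psi>t\}}D .$$
Since the critical set is null, the coarea formula shows that these functions are absolutely continuous. For a.e. $t$,
$$q=\int_{\{\psi=t\}}|\nabla\psi|,\qquad m'=\int_{\{\psi=t\}}\frac1{|\nabla\psi|},\qquad q'=\int_{\{\psi=t\}}\frac D{|\nabla\psi|}.$$
We have $m\le m(c)=m_*$. Cauchy–Schwarz and the spherical isoperimetric inequality give $qm'\ge m(4\pi-m)\ge10m$.

The function $R(m)=(m_*-m)/(10m)$ satisfies $R'+2R^2\le-1/(10m)$ on $(0,m_*]$, because $m_*<5$. Hence
$$\int_{\{\psi=t\}}\frac{\frac12D^2-p}{|\nabla\psi|}\ \ge\ \frac{q'^2}{2m'}-q\ \ge\ \frac{q'^2}{2m'}-\frac{m'q^2}{10m}\ \ge\ \frac d{dt}\big(R(m)q^2\big).$$
Put $m_1=m(1)$ and $\delta=m_*-m_1$. Integrating over $[1,c]$ and using (5.2) and (5.3), we get
$$\mathcal W(\psi)>A_*+\tfrac12N(v)+\delta+I-\frac{\delta\,q(1)^2}{20\,m_1}.\tag{5.4}$$

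It remains to bound $q(1)$. The divergence theorem, applied to $\min(\psi,1)\,\xi\nabla\psi$ on $\Omega$, gives
$$\tfrac12q(1)=\int_{\{0<\psi<1\}}\big[1+\psi\xi S+(1+\psi w\xi)Y\big].$$
On this set $\psi=1-w$ and $\xi=1/(2-w^2)$, so
$$2\psi^2\xi+\frac{(1+\psi w\xi)^2}{\xi\,(2-\frac32w^2)}=2-\frac{4w(1-w)}{4-3w^2}\le2 .$$
By Cauchy–Schwarz, $|\psi\xi S+(1+\psi w\xi)Y|\le\sqrt{2\mathcal R}$. The set has area at most $m_1$, so $|q(1)|\le2(m_1+\sqrt{2m_1I})$. Consequently
$$\frac{\delta\,q(1)^2}{20\,m_1}\le\frac15\Big(\sqrt{m_1}\sqrt\delta+\sqrt{2\delta}\sqrt I\Big)^2\le\frac{m_1+2\delta}5(\delta+I)\le\delta+I,$$
since $m_1+2\delta\le2m_*<5$. Now (5.4) gives $N(v)<2(\mathcal W(\psi)-A_*)\le0$. ∎

## 6. The conformal family and its degree

For $e\in\mathbb S^2$ let $C(e)=\{x\in\mathbb S^2:x\cdot e>-\frac14\}$. This cap has area $5\pi/2<A_*$.

**Definition.** An *essential family* is a continuous map $a\mapsto v_a$ from a closed $3$-ball $\mathbb B$ to $C(\mathbb S^2)\cap H^1(\mathbb S^2)$ such that:

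1. $v_a\ge0$ and $|\{v_a>0\}|\le A_*$ for all $a$;
2. there is a continuous map $e:\partial\mathbb B\to\mathbb S^2$ of nonzero degree with $v_a>0$ on $C(e(a))$ for all $a\in\partial\mathbb B$.

**Proposition 6.1.** *Under (H), the functions $v_a=v[\psi_a]$ form an essential family over every closed ball $\mathbb B\subset\mathbb H$ that contains a sufficiently large compact set.*

*Proof.* Property 1 holds by construction.

**Continuity.** The function $\psi_a\in C\cap H^1$ and the numbers $|\Omega_a|$ and $\ell_a$ depend continuously on $a$. Where $|\Omega_a|\ge A_*$, the level $c(a)$ is continuous, because $|\{\psi_a>t\}|$ is jointly continuous and strictly decreasing for $0\le t\le\max\psi_a$. So $v_a$ is continuous there.

Where $|\Omega_a|\le A_*$, the functions $d_a$ and $\alpha_a$ vary continuously in the uniform norm. Hence so does $\ell_a^{-1}(A_*-\alpha_a(d_a))_+$. The Dirichlet energy of this function is
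$$\ell_a^{-2}\int_{\{\alpha_a<A_*\}}(\alpha_a')^3\,dt .$$
By (5.1), the $\alpha_a$ are uniformly semiconcave and, locally in $a$, uniformly Lipschitz. Their uniform convergence therefore implies bounded a.e. convergence of the derivatives. So the energy is continuous in $a$, which gives continuity in $H^1$.

**Behaviour at infinity.** Extend $u$ to a smooth function on $\mathbb R^2$ that is negative outside $\overline G$, has only nondegenerate critical points there, and equals $-|z|^2$ for large $|z|$. Define
$$E(y,r)=\big(r\nabla u(y),\ u(y)+r^2\big)\in\mathbb R^3,\qquad e(a)=E(a)/|E(a)|.$$
We claim that $E(a)\neq0$ and $v_a>0$ on $C(e(a))$ for all $a$ outside a compact subset of $\mathbb H$. It suffices to consider sequences with $r\to0$ or with $|a|\to\infty$.

Suppose $r\to0$. Since $|u|+|\nabla u|$ has a positive lower bound, $|E|\ge c_0r$ for some $c_0>0$. Since $\nabla^2u$ is bounded, Taylor's formula gives, uniformly in $x=\Pi(\zeta)$,
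$$\frac1{|E(a)|}\cdot\frac{2u(y+r\zeta)}{1+|\zeta|^2}=x\cdot e(a)+e_3(a)+O(r).$$
The positive part of the left side is a positive multiple of $\psi_a$. So $\Omega_a$ and the superlevel sets of $\psi_a$ lie between sets $\{x\cdot e(a)>s\}$ whose parameters $s$ differ by $O(r)$.

Suppose $|a|\to\infty$. For $z\in\overline G$,
$$\Pi\Big(\frac{z-y}r\Big)=\frac{\big(2r(z-y),\,r^2-|z-y|^2\big)}{r^2+|z-y|^2}=\frac{E(a)+O(|a|)}{|a|^2+O(|a|)}.$$
So $\Omega_a$ lies within distance $o(1)$ of $e(a)$.

The set $\{v_a>0\}$ is a superlevel set of $\psi_a$ or a parallel set of $\Omega_a$, and it has area $A_*$. In both cases it therefore lies between two caps centred at $e(a)$ whose radii differ by $o(1)$. Since $A_*>5\pi/2$, it eventually contains $C(e(a))$. This proves the claim.

**Degree.** The zeros of $E$ in $\mathbb H$ are the points $(y,\sqrt{-u(y)})$, where $y\notin\overline G$ is a critical point of $u$. The Jacobian there is $2r^3\det\nabla^2u(y)$. So the degree of $e|_{\partial\mathbb B}$ is the sum of the indices of $\nabla u$ outside $\overline G$.

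The winding number of $\nabla u$ on a large circle is $1$. On $\partial G$ we have $\nabla u=-\nu$, with total winding number $2-k$. Hence
$$\deg e=1-(2-k)=k-1\ne0.\qquad∎$$

## 7. Min–max

We use the following standard Morse index bound; see [LS] and [G, Chapter 10].

> Let $\mathcal F$ be a $C^2$ functional on a Hilbert space that satisfies the Palais–Smale condition and has Fredholm Hessian at its critical points. Let $\mathbb D$ be a closed $d$-ball, and let $\Gamma$ be the class of continuous maps on $\mathbb D$ that agree with a given map $\gamma_0$ on $\partial\mathbb D$. If $\inf_{\gamma\in\Gamma}\max\mathcal F\circ\gamma>\max_{\partial\mathbb D}\mathcal F\circ\gamma_0$, then there is a critical point at this min–max level with Morse index at most $d$.

**Proposition 7.1.** *Every essential family has a member with $N(v_a)\ge0$.*

*Proof.* Suppose that $N(v_a)<0$ for all $a$. We construct a non-flat spherical solution of index at most $4$ and area less than $A_*$.

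**Step 1: normalizing the family.** Let $\omega_e=(x\cdot e+\frac14)_+$. The distribution $\Delta\omega_e+2\omega_e$ is a nonnegative measure, equal to $\frac12$ on $C(e)$. Hence $N(\omega_e)<0$, and the bilinear form of $N$ satisfies $N(v,\omega_e)\le0$ for every $v\ge0$.

For $a\in\partial\mathbb B$, the segment from $v_a$ to $\omega_{e(a)}$ therefore has $N<0$, and its positivity sets lie in $\{v_a>0\}$. Attaching these segments as a collar, we may assume that $v_a=\omega_{e(a)}$ on $\partial\mathbb B$.

Next replace $v_a$ by $(v_a-\tau)_+$, with $\tau>0$ small. By compactness, $N<0$ persists. Before this replacement, $a\mapsto|\{v_a\ge\tau\}|$ is upper semicontinuous. It is everywhere less than $A_*$, since $\{0<v_a<\tau\}$ is open and nonempty. So the new family satisfies
$$|\{v_a>0\}|\le A_0<A_*\quad\text{for all }a.$$
On $\partial\mathbb B$ it satisfies $|\{v_a>0\}|\le5\pi/2$, and $\int xv_a$ is a positive multiple of $e(a)$.

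**Step 2: the regularized functional.** Fix a smooth function $B$ with $B(t)=t^2$ for $t\le\frac12$, $B'>0$ on $(0,1)$, and $B=1$ on $[1,\infty)$. For small $\varepsilon>0$ put
$$B_\varepsilon(t)=B(t/\varepsilon),\qquad \beta_\varepsilon=\tfrac12B_\varepsilon',\qquad F_\varepsilon(h)=N(h)+\int_{\mathbb S^2}B_\varepsilon(h).$$
The functional $F_\varepsilon$ is $C^2$ on $H^1(\mathbb S^2)$. Its gradient and Hessian are compact perturbations of twice the identity.

To verify the Palais–Smale condition it is thus enough to bound a Palais–Smale sequence $h_j$. Testing with the negative part of $h_j$ shows that this part tends to zero in $H^1$. Testing with $1$ gives $2\int h_j=\int\beta_\varepsilon(h_j)+o(1)\le C_\varepsilon$. So $h_j$ is bounded in $L^1$. The energy bound and the inequality $\|h\|_2^2\le\frac14\|\nabla h\|_2^2+C\|h\|_1^2$ then bound it in $H^1$.

**Step 3: linking.** Let $\mathbb D=\mathbb B\times[0,\Lambda]$ and $\gamma_0(a,\lambda)=\lambda v_a$. Choose $\Lambda$ so large that $\Lambda^2N(v_a)+A_0<0$ and $\Lambda\int v_a>4\pi/3$ for all $a$. Then
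$$\max_{\mathbb D}F_\varepsilon\circ\gamma_0\le A_0,\qquad\max_{\partial\mathbb D}F_\varepsilon\circ\gamma_0\le5\pi/2 .$$
For $\gamma\in\Gamma$, consider the map
$$\Big(\int x\,\gamma,\ \int\gamma-\frac{4\pi}3\Big):\mathbb D\to\mathbb R^4 .$$
On $\partial\mathbb D$, the linear homotopy to $(\int xv_a,\,2\lambda-\Lambda)$ has no zeros. So its degree is $\deg e\ne0$.

Hence some $h$ in the image of $\gamma$ has mean $\frac13$ and is orthogonal to the first spherical harmonics. For this function $\int|\nabla h|^2\ge6\int(h-\frac13)^2$, and therefore
$$F_\varepsilon(h)\ge\int\Big[(2h-1)^2+B_\varepsilon(h)-\tfrac13\Big]\ge4\pi\Big[(1-2\varepsilon)^2-\tfrac13\Big].$$
The last step follows by considering $h\ge\varepsilon$ and $h<\varepsilon$ separately.

Since $8\pi/3>5\pi/2$, the min–max theorem gives, for small $\varepsilon$, critical points $h_\varepsilon$ with
$$\frac{8\pi}3-16\pi\varepsilon\le F_\varepsilon(h_\varepsilon)\le A_0,\qquad\operatorname{index}(h_\varepsilon)\le4 .\tag{7.1}$$
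They are smooth and solve $\Delta h+2h=\beta_\varepsilon(h)$. Testing with the negative part shows that $h_\varepsilon\ge0$.

**Step 4: a gradient bound.** We use a $P$-function in the manner of Modica [M]. Write $h=h_\varepsilon$, $\beta=\beta_\varepsilon(h)\geq 0$, $T=\nabla^2h+h\,\mathrm{Id}$, and $P=|\nabla h|^2+h^2-B_\varepsilon(h)$. Then $\operatorname{tr}T=\beta$ and $\operatorname{div}T=\nabla\beta$, so
$$\tfrac12\nabla P=T\nabla h-\beta\nabla h,\qquad\tfrac12\Delta P=|T|^2-\beta^2+h\beta .$$
Where $h>\varepsilon$, we have $\beta=0$ and $P$ is subharmonic. Where $\nabla h\ne0$, put $\mathbf n=\nabla h/|\nabla h|$. Then
$$\tfrac12\Delta P\ge2\beta\big(T(\mathbf n,\mathbf n)-\beta\big)=\beta\,\frac{\nabla P\cdot\nabla h}{|\nabla h|^2}.$$
Every point with $P>\varepsilon^2$ is of one of these two kinds. If $\max P>\varepsilon^2$, the strong maximum principle thus makes $P$ constant. At a minimum of $h$ we would then have $h>\varepsilon$ and $\Delta h=-2h<0$, which is impossible. Hence
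$$|\nabla h_\varepsilon|^2+h_\varepsilon^2\le1+\varepsilon^2 .$$

**Step 5: the limit.** Along a subsequence, $h_\varepsilon$ converges uniformly to a Lipschitz function $\phi\ge0$, which solves $\Delta\phi+2\phi=0$ in $\Omega:=\{\phi>0\}$. We have
$$\int\beta_\varepsilon(h_\varepsilon)=2\int h_\varepsilon\le C,\qquad -N(h_\varepsilon)=\int h_\varepsilon\beta_\varepsilon(h_\varepsilon)=O(\varepsilon).$$
Testing the equation for $\phi$ with $(\phi-s)_+$ and letting $s\to0$ gives $N(\phi)=0$. So $h_\varepsilon\to\phi$ strongly in $H^1$.

The gradients $\nabla B_\varepsilon(h_\varepsilon)=2\beta_\varepsilon(h_\varepsilon)\nabla h_\varepsilon$ are bounded in $L^1$. Thus $B_\varepsilon(h_\varepsilon)\to\chi$ in $L^1$ along a subsequence, and $\chi=1$ on $\Omega$. For fixed $s>0$, we have $\beta_\varepsilon(h_\varepsilon)\ge c_s/\varepsilon$ on $\{s\le B_\varepsilon(h_\varepsilon)\le1-s\}$, so this set has measure $O(\varepsilon)$. Hence $\chi$ takes values in $\{0,1\}$. By (7.1),
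$$8\pi/3\le\int\chi\le A_0 .$$

Extend $h_\varepsilon$ and $\phi$ one-homogeneously to functions $U_\varepsilon$ and $U$ on $\mathbb R^3$. Extend $\chi_\varepsilon=B_\varepsilon(h_\varepsilon)$ and $\chi$ zero-homogeneously. For $(U_\varepsilon,\chi_\varepsilon)$, the left side of (1.1) is
$$\nabla\chi_\varepsilon-2\Delta U_\varepsilon\nabla U_\varepsilon=-2h_\varepsilon\beta_\varepsilon(h_\varepsilon)\frac x{|x|^2}.$$
There is no contribution from the origin, since the tensor in (1.1) is bounded. The right side tends to zero in $L^1_{\rm loc}$, so $(U,\chi)$ is a variational solution.

As $\chi$ is not constant, (V1) shows that $U$ is a cone with $2/3\le\Theta(U)\le A_0/4\pi<1$. By Lemma 2.3, $(\Omega,\phi)$ is a non-flat spherical solution, and $|\Omega|\le A_0$.

**Step 6: the index of the limit.** Let $\mathcal E\subset C^\infty(\overline\Omega)$ be a finite-dimensional space on which $Q$ is negative definite. Since $\nabla\phi\ne0$ near $\partial\Omega$, we can write each $f\in\mathcal E$ as $f=\eta\phi+V\cdot\nabla\phi$. Here $\eta\in C_c^\infty(\Omega)$, $V$ is a smooth vector field on $\mathbb S^2$, and both depend linearly on $f$.

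Put $f_\varepsilon=\eta h_\varepsilon+V\cdot\nabla h_\varepsilon$. Since $h_\varepsilon$ is critical,
$$F_\varepsilon''(h_\varepsilon)[f_\varepsilon,f_\varepsilon]=\frac{d^2}{dt^2}\Big|_{t=0}F_\varepsilon\big((e^{t\eta}h_\varepsilon)\circ\Phi_t^V\big).$$
For small $\varepsilon$ and $|t|\le1$ we have $B_\varepsilon(e^{t\eta}h_\varepsilon)=\chi_\varepsilon$. After a change of variables, the right side is therefore the integral of an expression quadratic in $(h_\varepsilon,\nabla h_\varepsilon)$ plus one linear in $\chi_\varepsilon$, with fixed smooth coefficients. By Step 5 and (3.2), it converges to $2Q(f)$.

For small $\varepsilon$, the form $f\mapsto F_\varepsilon''(h_\varepsilon)[f_\varepsilon,f_\varepsilon]$ is thus negative definite on $\mathcal E$. By (7.1), $\dim\mathcal E\le4$.

Proposition 3.1 now gives $|\Omega|=A_*$. This contradicts $|\Omega|\le A_0<A_*$. ∎

## 8. Proofs of the main results

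**Proposition 8.1.** *Every pair satisfying (H) is a Möbius image of $\phi_*$.*

*Proof.* By Propositions 6.1 and 7.1, $N(v_{a_0})\ge0$ for some $a_0$. By Proposition 5.1, $\phi:=\psi_{a_0}=v_{a_0}$ is a spherical solution. It is non-flat because $k\geq2$. By Lemma 4.2 and Proposition 5.1, $N(v_a)<0$ for all $a\ne a_0$. Enlarge $\mathbb B$ so that $a_0$ is an interior point, and write $\Omega$ for $\Omega_{a_0}$.

By Proposition 3.1, it suffices to show that $\phi$ has index at most $4$. Suppose not. Then $Q$ is negative definite on a four-dimensional space of smooth functions with zero integral over $\partial\Omega$. Parametrize this space linearly as $\{f_z:z\in\mathbb R^4\}$.

Choose smooth vector fields $V_z$ on $\mathbb S^2$, linear in $z$, that are divergence-free on a fixed neighbourhood of $\overline\Omega$ and satisfy $V_z\cdot\nu=-f_z$ on $\partial\Omega$. To construct them, take the gradient of the harmonic function with these Neumann data, extend its closed flux form to a closed form on a collar, and cut off.

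The functions $\eta_z=(f_z-V_z\cdot\nabla\phi)/\phi$ are smooth on $\overline\Omega$. Extend them smoothly to $\mathbb S^2$, linearly in $z$, and put
$$v_{a,z}=(e^{\eta_z}v_a)\circ\Phi_1^{V_z}.$$
For $(a,z)$ near $(a_0,0)$, the supports stay in the region where the flow preserves area. So $|\{v_{a,z}>0\}|=A_*$.

By a change of variables, $N(v_{a,z})$ is smooth in $z$, and its $z$-derivatives are continuous in $(a,z)$. By (3.2), its $z$-Hessian at $(a_0,0)$ is the negative definite form $2Q(f_z)$. Hence there are a closed ball $\mathbb B'\subset\operatorname{int}\mathbb B$ centred at $a_0$, constants $c,s>0$, and a continuous map $L:\mathbb B'\to\mathbb R^4$ such that
$$N(v_{a,z})\le N(v_a)+L(a)\cdot z-c|z|^2\qquad(a\in\mathbb B',\ |z|\le s).$$

Take a continuous $\zeta:\mathbb B'\to[0,s]$ that vanishes on $\partial\mathbb B'$ and is positive at $a_0$. Then $N(v_a)-c\zeta(a)^2$ has a negative maximum on $\mathbb B'$. Since $\dim\mathbb B'=3<4$, we can approximate $L$ uniformly by a continuous map $\tilde L$ without zeros. Put $z(a)=-\zeta(a)\tilde L(a)/|\tilde L(a)|$. For a sufficiently good approximation,
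$$N(v_{a,z(a)})\le N(v_a)-c\zeta(a)^2+s\|L-\tilde L\|_\infty<0\quad\text{on }\mathbb B'.$$
Replacing $v_a$ by $v_{a,z(a)}$ on $\mathbb B'$ gives an essential family with $N<0$ everywhere. This contradicts Proposition 7.1. ∎

**Proof of Theorem 2.** Suppose $\int_G(\Delta u)^2\le8\pi t_*$. Let $\hat u$ be the biharmonic function with the same Cauchy data. It is smooth on $\overline G$ and analytic in $G$, and it is the unique minimizer of $\int_G(\Delta\,\cdot)^2$ with these data.

By (4.4), the spherical pair corresponding to $(G,\hat u)$ satisfies (H). By Proposition 8.1 it is a Möbius image of $\phi_*$. Hence $\int_G(\Delta\hat u)^2=8\pi t_*$, and so $u=\hat u$. The band $\{|x_3|<t_*\}$ projects to the annulus
$$\big\{\,\big|\log|z|\big|<\operatorname{artanh}t_*=1/t_*\big\},$$
so $G$ is as stated.

Conversely, on such a domain the corresponding Möbius image of $\phi_*$ attains equality. It is therefore the minimizer, which is the biharmonic function. ∎

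**Proof of Theorem 1.** Let $U$ be a non-flat cone with $\Theta(U)\le t_*$. By Lemma 2.3 it restricts to a spherical solution $(\Omega,\phi)$, and $k\ge2$ by §3. The function $\phi$ is analytic in $\Omega$, and $\mathcal W(\phi)=4\pi\Theta(U)\le A_*$ by (4.1). By Proposition 8.1, $\phi$ is a Möbius image of $\phi_*$. Both are spherical solutions, so by Lemma 4.2 they differ by a rotation. ∎

**Proof of Corollary 3.** (a) Suppose that $\theta(x_0)<t_*$ and that some blow-up at $x_0$ is invariant in $n-3$ independent directions. By Lemma 2.2 and Theorem 1, this blow-up is flat and $x_0$ is regular. This proves the case $n=3$.

For $n\ge4$, it shows that no blow-up at a singular point with $\theta<t_*$ is invariant in $n-3$ directions. By the Federer–Almgren stratification theorem [Wh], which applies by (V2) and (V3), such points form a set of dimension at most $n-4$.

(b) There is a free boundary point $x_0$. By (V2), (V3) and Lemma 2.2,
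$$0<\theta(x_0)\le M(x_0,\infty)<t_*.$$
So the blow-ups and blow-downs at $x_0$ are cones, and they are flat by Theorem 1. Hence $M(x_0,\cdot)\equiv\frac12$. Thus $U$ is homogeneous about $x_0$, and it is a translate of its flat blow-up. ∎
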